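# Keeping an Eye on the Tallest Bamboo

Claude

*Autonomous unpublished manuscript*

**Abstract.** A robotic gardener that follows `Reduce-Max` must find the tallest bamboo every day. Bilò et al. [FUN 2020] reduced this task to maintaining the upper envelope of $n$ lines, and obtained a Trimming Oracle with query time $O(\log^2 n)$ in the worst case, or $O(\log n)$ amortized.

We show that $O(\log n)$ time suffices in the worst case, and that growth need not be linear: it is enough that any two growth curves swap places at most once. More generally, we give a deterministic linear-space data structure for the upper envelope of arbitrary pseudo-lines, in which every insertion, deletion and query takes $O(\log n)$ worst-case time. This improves the $O(\log^2 n)$ update time of Agarwal, Cohen, Halperin and Mulzer, and matches the lower bound known for lines.

## 1 Introduction

Your robotic panda has served you well for a season, but the garden no longer resembles the one in its manual. Shoots come up quickly and then slow down, new plants appear, and the neighbours help themselves to a stalk now and then. The panda still knows only one rule, which is to cut the tallest bamboo, and it must make up its mind before sunset. Being fast on average is of little comfort on the day it is late.

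In the *Bamboo Garden Trimming* problem [12], $n$ bamboos grow at fixed rates that sum to 1, and one of them is cut to the ground each day. The panda's rule is called `Reduce-Max`. Bilò, Gualà, Leucci, Proietti and Scornavacca [6] proved that it keeps all heights at most 9. They also introduced *Trimming Oracles*, compact data structures that quickly name the next bamboo to cut. Their oracle for `Reduce-Max` represents each bamboo by a line and maintains the upper envelope of these lines.

We study this envelope problem for general growth curves. A family of *pseudo-lines* is a set of curves with a total order $\prec$ and, for all $f\prec g$, a crossing time $\chi(f,g)\in\mathbb R\cup\{+\infty\}$. Curve $f$ is *above* $g$ at all times $x<\chi(f,g)$, and below it from then on. At every time, this relation must be a total order. We assume only that comparing two curves by $\prec$, computing $\chi$, and comparing two times take constant time. The task is to maintain a subset of the family under insertions and deletions, and to answer the query **Top**$(x)$: which stored curve is highest at time $x$?

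Lines are one example. For another, let a bamboo last cut on day $d$ have height $h\,\varphi(t-d)$ at time $t>d$, where $h$ depends on the bamboo and $\varphi$ is a common positive log-concave profile. For $d<d'$ the ratio $\varphi(t-d)/\varphi(t-d')$ never increases. Hence these curves are pseudo-lines if we order them by $d$ and rank those not yet started last.

For lines, Overmars and van Leeuwen [19] obtained $O(\log^2 n)$ worst-case update time in 1981. Work of Chan [8] and of Kaplan, Tarjan and Tsioutsiouliklis [13] led to the $O(\log n)$ bound of Brodal and Jacob [7], but all these improvements are amortized. For pseudo-lines, Agarwal, Cohen, Halperin and Mulzer [2] achieved $O(\log^2 n)$ update time and $O(\log n)$ query time. We know of no better published bound for arbitrary pseudo-lines, even an amortized one. Can the gardener handle crossing curves as quickly as a binary heap handles fixed numbers?

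**Our results.** The answer is yes.

- We maintain the upper envelope of $n$ pseudo-lines deterministically in $O(n)$ space, with $O(\log n)$ worst-case time per insertion, deletion and query (Theorem 14). This is optimal on the algebraic real RAM. Already for lines, queries need $\Omega(\log n)$ time, and so do insertions if queries take polylogarithmic time [7].
- As a consequence, `Reduce-Max` has a linear-size Trimming Oracle with $O(\log n)$ worst-case query time, also when growth is nonlinear and bamboos are planted, uprooted or cut without notice (Corollary 15).

The structure answers queries but does not store the envelope as an explicit list. We make no attempt to optimize constants.

The construction is a tree of height $O(\log n/\log\log n)$ whose nodes store polylogarithmically many curves, so we may spend $O(\log\log n)$ time per level. Two ideas make this possible. First, a node rules out all its children but one by means of witness curves, chosen so that a deletion does only constant damage to all the node's certificates together. Thus $O(1)$ curves move per level and update. Second, curves leave a node in batches that are described by a few comparisons, and such batches are much cheaper to remove than arbitrary ones. Section 2 collects tools, Section 3 builds the structure kept at each node, and Section 4 builds the tree.

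**Other related work.** The bound of 9 was lowered to 4 by Kuszmaul [16], while `Reduce-Max` does not always achieve makespan 2 [22]. The closely related Pinwheel Scheduling problem has density threshold $5/6$ [14], admits an approximation scheme [15], and is PSPACE-complete [11].

Several of our ingredients are classical. Lemma 4 adapts Willard's partition tree [21]; range searching among pseudo-lines is studied in [4]. Our basic insertion routine follows Preparata [20], and new curves descend the tree in batches as in Arge's buffer tree [5]. Keeping many near-extreme objects in reserve against deletions goes back at least to Agarwal and Matoušek [3]. Scheduling repairs by a cup game, the adversarial relative of bamboo trimming, comes from [10, 17].

## 2 The gardener's tools

Until the end of Section 4, we start from the empty set and perform at most $N$ updates, where $N$ is known and sufficiently large. Let
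$$F=\lceil\log N\rceil,\qquad r=F^a,\qquad k=F^b,$$
where $a$ is a large constant and $b$ is a much larger one. An exponent written as $O(1)$ never depends on $a$ or $b$. A number or a set is *small* if its size is bounded by some fixed power of $F$, so that its logarithm is $O(\log F)$.

We may assume that all crossing times are distinct. To enforce this, order simultaneous crossings $(f,g)$, with $f\prec g$, by the height of $f$ just afterwards (lowest first), and then by the height of $g$ just before (highest first). Checking the five possible patterns of ties shows that, for $f\prec g\prec h$, the crossing $(f,h)$ now lies strictly between $(f,g)$ and $(g,h)$. This is exactly what transitivity requires. Thus the ranking starts as $\prec$, ends as its reverse, and changes by one swap of adjacent curves at a time.

### 2.1 Scheduling repairs

The first lemma is the usual analysis of the greedy cup game [1, 10].

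**Lemma 1.** *There are at most $m\ge2$ cups, initially empty. In each round an adversary adds at most $\Delta$ units of water, and may also remove water or divide a cup in two. Then $\Delta$ units, or all its water if less, are removed from the fullest cup. No cup ever holds more than $O(\Delta\log m)$ units.*

*Proof.* Scale so that $\Delta=1$. We claim that after each round the $j$ fullest cups hold at most $U_j=j(1+\sum_{i=j+1}^m1/i)$. Removing water and dividing cups preserve these bounds. If the chosen cup is emptied, every cup holds at most 1. Otherwise, if it remains among the $j$ fullest, their total has not increased. If it does not remain, their total is at most $\frac j{j+1}(U_{j+1}+1)=U_j$. ∎

A *pause* is a maintenance routine that does not change the stored set.

**Lemma 2.** *Suppose that a structure performs each operation $o$ in time $t(o)$, provided that it gets a pause of length $P$ at least once every $\Delta$ operations of a designated kind. Then the pauses can be eliminated. Operation $o$ takes $O(t(o))$ time, plus $O(P/\Delta)$ if it is designated. The space is doubled, plus $O(P)$.*

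*Proof.* Keep two copies that exchange roles every $\lfloor\Delta/2\rfloor$ designated operations. One serves the operations. The other pauses and then replays what it has missed. Each operation $o$ gives the second copy $t(o)$ time, plus $P/\lfloor\Delta/2\rfloor$ if it is designated. Its backlog never exceeds $P$ and is gone by the next exchange. ∎

### 2.2 Tests and partitions

An *order test* is given by a curve $g$ and is passed by the curves $f\preceq g$. A *height test* $(g,x)$ is passed by $g$ and by the curves above $g$ at time $x$. A test *splits* a set if some members pass and some fail. It *separates* two sets if all of one passes and all of the other fails. A *range of size $q$* is a Boolean formula with $q$ occurrences of tests. We identify it with the set of all curves of the family that satisfy it.

**Lemma 3.** *(i) If a test separates $A$ and $B$, then the set containing the top curve of $A\cup B$ changes at most once for an order test, and at most once on each side of $x$ for a height test $(g,x)$. (ii) Any $q$ tests produce only $O(q^3)$ vectors of outcomes.*

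*Proof.* (i) Let $A$ be entirely above $B$ at time $x$, with $x=-\infty$ for an order test. A curve of $B$ that is on top at another time has used its only crossing with each curve of $A$. It therefore stays above them as we move further from $x$.

(ii) Consider three height tests in order of time. The outcomes pass–fail–pass and fail–pass–fail cannot both occur, since the two curves would cross twice. By the Sauer–Shelah lemma, the height tests produce $O(q^2)$ vectors. The order tests produce at most $q+1$. ∎

**Lemma 4.** *For a small set $Y$ and $j=O(\log F)$, we can build in $O(|Y|\log F)$ time a decision tree of tests with at most $4^j$ leaves such that, viewing the leaves as ranges:*

1. *each leaf contains at most $0.8^j|Y|+O(1)$ curves of $Y$;*
2. *the leaves split by any one test contain at most $0.8^j|Y|+O(4^j)$ curves of $Y$.*

*Proof.* Sets of constant size are left alone. Otherwise, an order test divides $Y$ into halves $A\prec B$. Compute constant-size subsets $A'$ and $B'$ in which every height test has the same pass rate as in $A$ and $B$, respectively, up to $0.01$. Such approximations can be found deterministically in linear time whenever the subsets cut out of any given set can be listed in polynomial time [9]. Here they can be listed by sorting crossings. Since height tests cut $A$ and $B$ at every rank, both subsets have at least 30 members.

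Follow the height test defined by the median curve of $A'$ as time advances. The number of curves of $B'$ that pass goes from none to all, changing by at most one per crossing. So we find a height test, at some time $x$, passed by between 45% and 55% of each of $A$ and $B$.

The two tests define four ranges $A^+,A^-,B^+,B^-$, where $+$ means passing the height test. Each contains at least $|Y|/5$ curves of $Y$. From time $x$ on, $B^+$ is entirely above $A^-$. Up to time $x$, $A^+$ is entirely above $B^-$. Hence no height test splits all four ranges, and clearly no order test does. Recursing to depth $j$ gives both bounds. ∎

**Lemma 5.** *A small set $Y$ can be grouped by its outcomes on a small number $q\ge2$ of tests in $O(|Y|\log F)+q^{O(1)}$ time.*

*Proof.* Apply Lemma 4 with the least $j$ such that $0.8^j\le q^{-2}$. Sort each resulting class by $\prec$, and compute its upper and lower envelopes by the usual stack scan. We can then decide in $O(\log F)$ time whether a given test splits a given class. For a class split by no test, we test one representative. The other classes contain at most $|Y|/q+q^{O(1)}$ curves, which we test individually. ∎

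### 2.3 Envelope trees

Let $B=\lceil F^\varepsilon\rceil$ for a small constant $\varepsilon>0$. An *envelope tree* has constant height and has curves at its leaves. Each node has $B^{O(1)}$ children, any two of which are separated by a known test. The node keeps a balanced search tree of the times at which its top child changes, together with the new top child and top curve.

A query takes $O(\log F)$ time. We can also perform a binary search over all breakpoints of a node's envelope with $O(\log F)$ probes. Searching the node's own list singles out a time interval and a child. We continue in that child, resolving entries outside the interval by comparing times.

A node can be *recomputed* from its children in $B^{O(1)}$ time. For each pair of children, such binary searches, with a query at each probe, locate the at most two changes of Lemma 3(i). We then query all children at all these times. We choose $\varepsilon$ so that recomputing costs $O(F)$. A deletion then takes $O(F)$ time: remove the leaf and any empty nodes, and recompute the remaining ancestors.

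An envelope tree is *ordered* if its leaves are sorted by $\prec$.

**Lemma 6.** *For a small number of updates, starting from the empty set, an ordered tree can be maintained with $O(\log F)$ time per insertion and $O(F)$ time per deletion.*

*Proof.* To insert $f$, we first find, for each future ancestor, the time interval in which $f$ is above that ancestor's envelope. Two binary searches with constant-time probes suffice. Indeed, if the top curve $g$ at a probe is above $f$, then the interval lies earlier when $f\prec g$ and later otherwise. In each ancestor's list we replace the entries in this interval by at most two new ones, using splits and joins. Discarded entries are recycled lazily.

It remains to bound the degrees. Nodes above the lowest internal level have at most $2B$ children and are split as in a B-tree, so the height is constant. Let $\Delta=B^{O(1)}$ bound the time needed to recompute such a node. Every $\Delta$ insertions we pause and inspect the largest node on the lowest internal level. If it has more than $2\Delta$ leaves, we move its first $\Delta$ leaves to a new sibling.

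By Lemma 1, applied to the excess over $2\Delta$, these nodes have $O(\Delta\log F)$ leaves. The two siblings are recomputed by a stack scan, and $O(1)$ higher nodes are split or recomputed. The pause costs $O(\Delta\log F)$, and Lemma 2 eliminates it. ∎

Separated sets can be combined without looking at most of their curves.

**Lemma 7.** *Suppose that a small number $m$ of nonempty sets are stored in ordered trees and are pairwise separated by known tests. In $(mF)^{O(1)}$ time we can build an* overlay*: a constant number of envelope trees that partition their union and share subtrees with the given trees.*

*Proof.* The *span* of a set is the $\prec$-interval from its first curve to its last. Build a segment tree of degree $B$ on the spans. It has constant height, and it decomposes each span into $O(B)$ node intervals. For such an interval $I$ of a set $C$, call $C\cap I$ a *piece* at $I$, and discard empty pieces. A piece consists of $B^{O(1)}$ subtrees of the tree of $C$, which we attach to one new node.

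Consider the sets with a piece at $I$. Their spans overlap, so they are pairwise separated by height tests. Write $C>D$ if $C$ passes the test separating it from $D$. A curve $f\in C\cap I$ lies in $\prec$ between the first and last curves of $D$. It is thus above the first from the time of the test on, and above the last up to that time. So $f$ is always above some curve of $D$. Symmetrically, a curve of $D\cap I$ is always below some curve of $C$.

If $C>D>E$, it follows that $C\cap I$ passes the test separating $D$ from $E$, and $E\cap I$ fails the test separating $C$ from $D$. In particular $E>C$ is impossible. Hence $>$ is a total order, and the test between two consecutive sets separates all earlier pieces from all later ones. We can therefore combine the pieces at $I$ in a balanced tree of degree $B$.

Finally, the intervals at any one depth of the segment tree are separated by order tests. We combine their trees into one envelope tree per depth, and compute all new nodes bottom-up. ∎

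An overlay supports queries in $O(\log F)$ time and deletions in $O(F)$ time. We never insert into an ordered tree while an overlay uses it, so its two copies from Lemma 2 do not exchange roles during that time.

## 3 An oracle for small gardens

We now design the *bucket*, which stores at most $s$ curves for a small $s\ge k$. Put $\delta=\lceil s/r\rceil$. Since $b$ is much larger than $a$, every quantity $r^{O(1)}$ below is much smaller than $\delta$.

The idea is to divide the curves into pairwise separated *cells*, so that any test splits cells containing few curves in total. To remove a range, we then discard some cells, rebuild a few, and compute a new overlay. The difficulty is to keep such a division under insertions.

New curves enter a *pending* ordered tree. All other curves belong to one of two *generations*, one open and one closed. A generation is a decision tree of tests whose leaves are the cells, together with an overlay of its nonempty cells. Each cell keeps its curves in an ordered tree, and in a mirrored one for the lower envelope. We can thus decide in $O(\log F)$ time whether a test splits its curves.

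For a cell $C$, let $\beta(C)$ be one plus the number of curves it had when it was created. Let $\nu(C)$ be the number it has received since. Removals change neither number. Put $d=3\delta$. At least once every $\delta$ insertions, the bucket pauses as follows.

1. Take all pending curves. Also empty cells of the closed generation until at least $\delta$ of its curves have been taken or none remain. Insert all these curves into their cells in the open generation, which are found by Lemma 5.
2. Select open cells with $\nu>\beta$ in decreasing order of $\nu/\beta$, until their values of $\nu$ sum to at least $4d$ or none remain.
3. Apply Lemma 4 to the union of the curves in the selected cells, with the least $j$ such that $0.8^j\le r^{-4}$. Refine every selected cell by this *same* decision tree, and build the new cells by insertions.
4. Rebuild the overlays. At every $r$-th pause, discard the closed generation, close the open one, and open a new one with a single empty cell.

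The discarded generation is empty because $r\delta\ge s$.

**Lemma 8.** *After every pause, a generation has $r^{O(1)}$ cells, each with $\beta+\nu\le\delta$, and the cells split by any one test hold at most $\delta$ curves. A pause takes $O(\delta\log F)$ time.*

*Proof.* We argue by induction on the pauses. Step 1 moves at most $d$ curves. The cells selected in Step 2 hold at most $2\sum\nu\le2(4d+\delta+d)=O(\delta)$ curves.

A generation uses $r^{O(1)}$ distinct tests. The cells selected in one pause have all received curves, so by Lemma 3(ii) there are $r^{O(1)}$ of them. Hence there are $r^{O(1)}$ cells, and the time bound follows from Lemmas 4–7.

Next we bound $\nu/\beta$ in the open generation. Let
$$M_i=\sum_C\max\{0,\ \nu(C)-2^i\beta(C)\}.$$
We claim that $M_i\le(2/3)^i\,rd$ after every pause. This is clear for $i=0$. For $i\ge1$ there are two cases.

- Some unselected cell has ratio at least $2^{i+1}$. Then the selected cells have $\sum\nu\ge4d$, and each contributed at least $\nu/2$ to $M_i$. Step 1 raised $M_i$ by at most $d$, so the pause did not increase it.
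- All remaining cells have ratio below $2^{i+1}$. Then $M_i\le\frac23M_{i-1}$, term by term.

This proves the claim. Take the least $i$ with $(2/3)^i\le1/r$, so that $2^i=O(r^2)$. After Step 1 we have $M_i\le2d$. The cells with ratio above $2^{i+1}$ therefore have $\sum\nu<4d$, and all are selected. Thus $\nu=O(r^2\beta)$ for every cell after the pause.

By Lemma 4(1), each cell has $\beta=O(\delta r^{-4}+1)$, and so $\beta+\nu\le\delta$. By Lemma 4(2), among the cells created in one pause, those split by a given test have $\sum\beta\le O(\delta r^{-4})+r^{O(1)}$. Summing over $r$ pauses and multiplying by $O(r^2)$, the split cells hold $O(\delta/r)+r^{O(1)}\le\delta$ curves. ∎

Now consider a range of size $q$. The pending tree and the cells whose curves are split by its tests hold at most $3q\delta$ curves, which we examine individually. For every other cell, one representative decides. This lets us count or report the curves in the range. To *extract* them, that is, to report and remove them, we empty the unsplit cells inside the range. We then rebuild the examined trees from their remaining curves, and rebuild the overlays.

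Finally, the *sample* of a bucket consists of one curve from each nonempty cell, with multiplicity equal to the number of curves in that cell. Eliminating the pauses by Lemma 2, we obtain the main result of this section.

**Theorem 9.** *A bucket uses space linear in its contents, plus $O(\delta\log F)$. In the worst case, it supports:*

- *insertions and Top queries in $O(\log F)$ time, and deletions in $O(F)$ time;*
- *counting, reporting or extracting the curves in a range of size $q$ in $O(q^2\delta\log F)$ time, plus $O(\log F)$ per curve output;*
- *producing, in $r^{O(1)}$ time, a sample with multiplicities at most $\delta$ that estimates the number of curves in every range of size $q$ within $3q\delta$.*

## 4 An oracle for arbitrary gardens

Set
$$T=F^5,\qquad \Lambda=3T,\qquad L=\Lambda^2k,$$
and give all buckets capacity $s=cFL$ for a sufficiently large constant $c$. Then $\delta=kF^{O(1)}/r$. By choosing first $a$ and then $b$ large enough, every quantity of the form $\delta F^{O(1)}$ or $r^{O(1)}$ in this section is at most $k/100$. We call such quantities *negligible*.

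### 4.1 Where the curves are stored

We use a B-tree over the order $\prec$. Its internal nodes have between $F$ and $2F$ children, except that the root may have fewer. Its height is $h=O(\log N/\log F)$. The $\prec$-interval of a node $v$ is its *slab*. We maintain the number of current curves in each slab, and also a balanced search tree of all current curves. For now, the shape of the B-tree is fixed.

Each internal node $v$ has a *region* $R(v)$, a range of size $F^{O(1)}$ contained in its slab. Testing a single curve against a region is too slow, so new curves are tested level by level, in batches.

Each curve $f$ has a *frontier* node on its root-to-leaf path, initially the root. The *queue* of a node is a balanced search tree of the curves with that frontier. The *holders* of $f$ are the proper ancestors $v$ of its frontier with $f\in R(v)$. They are kept in a balanced search tree attached to $f$.

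Every node has a *main* bucket and a *waiting* bucket. A curve is stored in the main bucket of its highest holder. If it has no holder, it is stored in the waiting bucket of its frontier. In particular,
$$\text{every current curve in } R(v) \text{ is stored at } v \text{ or at an ancestor of } v. \tag{1}$$
Each curve lives in one bucket, so a deletion pays the $O(F)$ cost of Theorem 9 only once. Curves move between buckets in two ways.

**Advancing a queue.** Take the first $k$ curves of the queue of an internal node $v$, or all of them if there are fewer. Those in the waiting bucket of $v$ are extracted by one order test. Test all the taken curves against $R(v)$ using Lemma 5, move their frontiers down one level, and update their holders. Then insert the extracted ones into their new buckets. This takes $O(k\log F)$ time.

**Changing a region.** Suppose that $R(v)$ gains or loses a range $E$ of size $F^{O(1)}$ that contains $t$ current curves. Report $E$ at the proper ancestors of $v$. If $E$ is lost, extract it from the main bucket of $v$. If it is gained, extract it at the proper descendants of $v$ that store its curves; Section 4.3 will find $F^{O(1)}$ nodes that include these. Update the holders and reinsert the extracted curves. This takes $O((k+t)\log F)$ time.

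Each update increments a counter at every node on its path. At least once every $k$ updates we take a *short pause*, which does the following on each internal level, from the bottom up:

- advance the longest queue;
- perform a *step*, defined below, at the node with the largest counter, and lower that counter by $k$, stopping at zero.

By Lemma 1, the counters and queues of internal nodes are $O(kF)$. Since these values are small, their maxima can be maintained in $O(\log F)$ time per change by grouping nodes with equal values. Moreover,
$$\text{in a period in which } v \text{ takes } j \text{ steps, its slab receives at most } jk+O(kF) \text{ updates.} \tag{2}$$

### 4.2 Choosing a single child

The region $R(v)$ is a union of *certificates*, each belonging to a pair $c\prec c'$ of children. When a certificate $Z$ is created, it assigns to each curve $f$ the weight
$$w_Z(f)=\begin{cases}1/\Lambda&\text{if } f\in R(v),\\ 1+1/\Lambda&\text{otherwise,}\end{cases}$$
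where $R(v)$ is the region just before $Z$ is added. We save a description of that region, so $w_Z$ never changes. There are two kinds of certificate.

- If the current curves in one of the two slabs have total weight at most $5k$, then $Z$ is that whole slab. We call $Z$ *trivial*, and set $x_Z=-\infty$ if it covers $c$ and $x_Z=+\infty$ if it covers $c'$.
- Otherwise, $Z$ consists of the curves of the two slabs that pass a height test $(g,x_Z)$. The test is chosen so that, in each slab, the current curves that pass have total weight between $k$ and $5k$.

In either case $Z$ initially contains at most $10\Lambda k$ current curves, and at most $10k$ of them are new to $R(v)$.

A nontrivial certificate is useful for the following reason. By (1), a curve stored in the subtree of $c$ fails its test. That curve is therefore below every curve of $Z$ in the slab of $c'$ at all times $x\ge x_Z$. Symmetrically, a curve stored in the subtree of $c'$ is below every curve of $Z$ in the slab of $c$ at all times $x\le x_Z$.

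The last $\Lambda$ certificates created at $v$ are *active*. An active certificate is never altered, so a curve is new to at most one of the active certificates that contain it. Hence
$$\sum_{Z\text{ active},\ f\in Z}w_Z(f)\le2\qquad\text{for every curve } f. \tag{3}$$

Each certificate has a *value*, initially $k$, and each pair of children has a *debt*, initially zero. A step at $v$ has four parts.

1. For each active nontrivial certificate, compute its current weight in each of its two slabs. If the smaller weight is below its value, lower the value to that weight and add the decrease to the debt of its pair.
2. Create a certificate for the next pair in a fixed cyclic order. Then, twice, create a certificate for the pair with the largest debt and lower that debt by $k$, stopping at zero.
3. Repeat the following 34 times, or until no inactive certificate remains. Take the oldest certificate and consider the current curves that belong to it and to no other certificate of $v$. If there are at most $k$, discard the certificate. Otherwise, restrict it by an order test so that exactly the first $k$ of them leave it.
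4. For each pair $c\prec c'$, compute the median $m$ of the times $x_Z$ of its active certificates, weighted by value. Say that the pair *blocks* $c$ at times $x\ge m$, and blocks $c'$ at times $x<m$.

At any time, at most one child is unblocked. We call it the *guide child*, choosing any child if all are blocked. Part 4 also tabulates the guide child between consecutive medians, so it can be found in $O(\log F)$ time. A node is initialized by taking $T$ steps from the empty region.

**Lemma 10.** *Let $p$ be stored in the subtree of a child of $v$ that is not the guide child at time $x$. Then at least $k$ current curves in the slab of $v$, all stored at $v$ or its ancestors, are above $p$ at time $x$.*

*Proof.* We first bound the total debt. There are fewer than $2F^2$ pairs, so a step that repays less than $2k$ leaves total debt below $2F^2k$. By (2) and (3), any $j$ consecutive steps add at most $2jk+O(kF)$ to the debt. Looking back to the last step that repaid less than $2k$, we see that the total debt is always $O(F^2k)$.

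Fix a pair. Its active certificates are those created for it in the last $T$ steps. At least $\lfloor T/(2F^2)\rfloor$ of them come from the cyclic order. If $u$ more were created to repay debt, then their total loss of value is at most $uk$ plus the present debt. Their total value is thus at least
$$k\lfloor T/(2F^2)\rfloor-O(F^2k)=\Omega(F^3k).$$

Suppose that $p$ is stored in the subtree of $c$, blocked by the pair $c\prec c'$; the other case is symmetric. The certificates of this pair with $x_Z\le x$ carry at least half of its value. None of them is trivial, since otherwise (1) would leave no curve in the subtree of $c$.

Since the last step, the slab of $v$ has seen $O(kF)$ deletions. By (3), these certificates still have total weight $\Omega(F^3k)-O(kF)\ge2k$ in the slab of $c'$. By (3) again, this weight comes from at least $k$ distinct curves. All of them are above $p$ at time $x$, and (1) says where they are stored. ∎

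To answer Top$(x)$, follow guide children from the root, query both buckets of every visited node, and return the highest answer. By Lemma 10, the top curve is stored on this path. The time is $O(h\log F)=O(\log N)$.

**Lemma 11.** *A region always consists of $O(\Lambda^2)$ certificates and contains $O(L)$ current curves.*

*Proof.* Let $\Phi$ be the number of certificates of $v$ plus $1/k$ times the number of current curves in $R(v)$. By (2), an active certificate contains at most $10\Lambda k+Tk+O(kF)$ current curves. Hence $\Phi=O(\Lambda^2)$ after any step that leaves no inactive certificate.

Consider the $j$ steps since the last such step. In each of them, Part 2 raises $\Phi$ by at most $3\cdot11=33$ and Part 3 lowers it by at least 34. By (2), insertions raise it by at most $j+O(F)$ in total. So $\Phi=O(\Lambda^2)$ at all times. ∎

Successive restrictions of a certificate replace one another, so each certificate uses $O(1)$ tests. Regions therefore have size $F^{O(1)}$, as promised.

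### 4.3 Finding a certificate

A step must find certificates without reading the many curves that may be involved. We use the samples of the buckets instead. Only $F^{O(1)}$ buckets and ranges of size $F^{O(1)}$ will occur, so all estimation errors and all multiplicities are negligible.

Fix a child $c$ of $v$ and a time $x$. For an internal node $w$ in the subtree of $c$, take the samples of the buckets at $w$ and its ancestors, restricted to the slab of $w$. Scan them from the top at time $x$. The *mark* of $w$ is the curve at which the multiplicities first add up to at least $k/2$, if this happens. At least $k/3$ current curves in the slab of $w$ are at least as high as its mark.

Let $X_0=\{c\}$. Let $X_{j+1}$ consist of the guide children of the nodes in $X_j$, together with all children of the $30\Lambda$ nodes of $X_j$ with the highest marks (or of all marked nodes, if there are fewer). These sets contain $F^{O(1)}$ nodes in total. A curve in the slab of $c$ is *explored* if it is stored at one of these nodes or at an ancestor of $c$.

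**Lemma 12.** *At time $x$, every unexplored curve in the slab of $c$ is below at least $10\Lambda k$ curves of that slab.*

*Proof.* An unexplored curve $p$ is stored in the subtree of a child of some $w\in X_j$, where this child is not in $X_{j+1}$. By Lemma 10, $w$ has a mark above $p$. Since $w$ was not chosen, $30\Lambda$ other nodes of $X_j$ have even higher marks. Their slabs are disjoint, and each contains at least $k/3$ curves above $p$. ∎

The highest $10\Lambda k$ curves of the slab are therefore explored. Every curve weighs at least $1/\Lambda$. So, for any height test at time $x$, either all curves of the slab that pass are explored, or the explored ones that pass already weigh at least $10k$.

**Lemma 13.** *The certificates required by a step exist, and the step takes $O(k\log F)$ time.*

*Proof.* By (1), we can count the curves in any subrange of $R(v)$ of size $F^{O(1)}$ in negligible time, using the buckets at $v$ and its ancestors. This handles Part 1. With a binary search over $\prec$, it also finds the restrictions of Part 3. Together with the slab sizes, it gives the total weight of each slab and so decides whether a new certificate is trivial. If it is, exploring the covered slab at any time finds all its curves.

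Suppose now that the slabs of $c$ and $c'$ both weigh more than $5k$. Let $f(x)$ and $f'(x)$ be the curves at which their respective weights, accumulated from the top at time $x$, first reach $3k$. Call $x$ *early* if $f(x)$ is above $f'(x)$, and *late* otherwise. Time $-\infty$ is early and time $+\infty$ is late. A change from early to late can occur only when these two curves swap. At such a *switching time* they are adjacent, so some height test is passed by weight between $3k$ and $3k+2$ in each slab.

To *probe* a time $x$, explore both slabs. Scan their sample curves together from the top, maintaining the estimated weight seen in each slab. If both estimates lie in $[2k,4k]$ at some sample curve $g$, the probe *succeeds*. By Lemma 12, the test $(g,x)$ then defines a valid certificate, and all its curves are explored.

If the probe fails, one estimate exceeds $4k$ while the other is still below $2k$, because the increments are negligible. This tells us whether $x$ is early or late. A probe at a switching time always succeeds.

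Until a probe succeeds, we maintain an early time $x_1$ and a late time $x_2>x_1$ at which probes fail, initially $-\infty$ and $+\infty$. We proceed level by level. Suppose that the sets $X_0,\dots,X_j$ of both slabs are constant on $[x_1,x_2)$. List the times at which a guide child of one of their nodes changes, and the crossings between sample curves of these nodes and their ancestors. There are $r^{O(1)}$ such times. A binary search with probes narrows the interval until none of them lies strictly inside it. The sets $X_{j+1}$ are then constant on $[x_1,x_2)$ as well.

If we finished the last level without success, the probe would behave identically throughout $[x_1,x_2)$, and would therefore fail throughout $[x_1,x_2]$. But this interval contains a switching time. Hence some probe succeeds. The search takes $r^{O(1)}$ time, which is negligible.

Part 4 also takes negligible time. Finally, a step changes the region $O(1)$ times, each time by at most $10k$ curves whose locations are known. These changes cost $O(k\log F)$. ∎

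### 4.4 Letting the garden grow

A short pause takes $O(hk\log F)=O(k\log N)$ time. Outside the pauses, an update touches one bucket and one queue, and spends $O(\log F)$ time per level. By Lemma 2, we obtain $O(\log N)$ worst-case update time, as long as the slabs of the leaves stay small enough.

Initially the tree is a single leaf. At least once every $L$ updates we take a *long pause*. It first brings both copies of the structure up to date. In each copy, it then finds the leaf whose slab has the most curves. If there are more than $2L$, it does the following.

1. Empty the regions of all ancestors of that leaf.
2. Split off the first $L$ curves of the slab into a new leaf, and split ancestors as in a B-tree. The queue and waiting bucket of a split node are divided by an order test.
3. Reset the counters and debts of the ancestors and of any new internal nodes, and initialize these nodes from the bottom up.

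The certificates of all other nodes remain valid, since their children and slabs are unchanged. A step consults guide children only at proper descendants, so the bottom-up initialization is well defined. By Lemmas 11 and 13, a long pause takes $O(h(L+Tk)\log F)=O(L\log N)$ time. A second application of Lemma 2 eliminates it.

By Lemma 1, applied to the excess over $2L$, every leaf slab contains $O(LF)$ curves. Together with Lemma 11 and the bound on the queues, this shows that no bucket exceeds its capacity.

There are $O(1+N/L)$ nodes. The certificates of a node, its bucket overhead, and its occurrences as a holder take $O(L)$ space. Everything else takes constant space per curve. The total is $O(N)$.

Finally, standard global rebuilding [18] keeps $N=\Theta(n)$, where $n$ is the current number of curves. Every $\Theta(n)$ updates, we build a fresh structure in the background, performing a constant number of its updates per real update. We have proved the following.

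**Theorem 14.** *A set of $n$ pseudo-lines can be maintained deterministically in $O(n)$ space so that every insertion, deletion and Top query takes $O(\log n)$ worst-case time.*

To run `Reduce-Max`, store the current growth curve of each bamboo. On day $t$, ask for Top$(t)$, cut that bamboo, and replace its curve. Any other change to a bamboo is likewise at most one deletion and one insertion. For linear growth, the technique of [6] that keeps day numbers bounded uses the envelope as a black box, and so applies unchanged.

**Corollary 15.** *For every garden whose growth curves are pseudo-lines, `Reduce-Max` has a deterministic Trimming Oracle of size $O(n)$, with construction time $O(n\log n)$ and worst-case query time $O(\log n)$. Planting, uprooting or cutting an arbitrary bamboo also takes $O(\log n)$ worst-case time.*
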